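\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\p}{\partial}
\newcommand{\po}{\phi^o}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\,\llcorner\,}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Lip}{\operatorname{Lip}}

\title[Crystalline curvature flow of planar partitions]{Crystalline curvature flow of planar partitions: long-time existence through topological changes}
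\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove global existence for the curvature flow of planar partitions whose surface tensions are general norms, crystalline ones included. We first construct a flow of multiplicity one, with possibly different norms on different interfaces, which solves the equation apart from countably many surgeries of arbitrarily small total area. For a single crystalline norm, its interface is a locally finite network at every time, and moves by the curvature of a minimal Cahn-Hoffman field. For any single norm we also obtain, without surgeries, an integral Brakke flow which transports the phases.
\end{abstract}

\maketitle

\section{Introduction}

A polycrystalline film is modelled by a partition of the plane into phases, or grains. The interface $\Sigma_{ij}$ between phases $i$ and $j$ carries a norm $\po_{ij}$, its surface tension, and moves so as to decrease the energy
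$$
\sum_{i<j}\int_{\Sigma_{ij}}\po_{ij}(\nu)\,d\cH^1 .
$$
The formal gradient flow is
\begin{equation}\label{eq:law}
V=-\po_{ij}(\nu)\,\kappa\qquad\text{on }\Sigma_{ij}.
\end{equation}
Here $V$ is the normal velocity, and $\kappa$ is the tangential divergence of a Cahn-Hoffman (CH) field $N\in\p\po_{ij}(\nu)$ whose values balance at the junctions. Edges collapse and grains disappear in finite time, so a description of grain growth has to pass through changes of topology.

When the norms are crystalline, that is, their unit balls are polygons, the normal no longer determines $N$ and the curvature is nonlocal. For two phases the comparison principle gives a global theory \cite{CMP,GP}. For networks, the flow was introduced by Taylor \cite{Taylor}. Short-time existence was proved for special triods in \cite{BCN,BK}, and in \cite{KNP,BK} for some networks with smooth elliptic norms. Bellettini, Kholmatov and Almuratov \cite{BKA} treat any number of triple junctions for the hexagonal norm. Their flow lasts until a segment vanishes, and can be restarted if the limit network has a particular form. Two obstacles to going further appear in these papers: nonpolygonal curves may emerge from a junction \cite{BCN}, and a grain may collapse onto a segment of multiplicity two \cite{BKA}. The only global result for crystalline partitions that we know is that of Bellettini, Chambolle and Kholmatov \cite{BCK}. It provides a H\"older continuous minimizing movement, which is not known to satisfy \eqref{eq:law}.

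In the Euclidean case global weak solutions, possibly with multiplicities, were constructed by Kim and Tonegawa \cite{KT,KT2}, following Brakke \cite{Brakke}. Stuvard and Tonegawa \cite{ST} showed that they transport the phases; see also \cite{LT}. The multiplicity-one solutions of Laux and Otto \cite{LO} are conditional on the convergence of the approximate energies. For the boundary of a single set, Antonini, De Rosa, Morini and Stuvard \cite{ADMS} recently obtained anisotropic Brakke flows when the surface tension is $C^1$ and strictly convex. The underlying theory of varifolds with bounded first variation \cite{Allard,Brakke,DDG,DR,KS} needs conditions of this kind, and crystalline norms satisfy neither of them.

In this paper we prove global existence with no smoothness or strict convexity. The initial partition is only required to have locally finite perimeter, with a mild bound at infinity, so half-lines are allowed. Our first result covers the polycrystalline model (see Theorem \ref{teo:existence}).

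\begin{theorem}\label{teo:intro1}
Suppose that $\po_{ij}<2\po_{ik}$ on the unit circle whenever $i,j,k$ are distinct. For every initial partition and every small $\delta>0$ there is a flow, defined for all $t\ge0$, which has multiplicity one, admits a balanced CH field at almost every time, and satisfies \eqref{eq:law} apart from countably many surgeries. Each surgery takes place in a disc of radius $\delta$. If the initial energy $\ell$ is finite, the energy dissipation inequality holds and the total area changed by all surgeries is at most $C\sqrt\delta\,\ell$.
\end{theorem}

The hypothesis is automatic for a single norm, and it holds for arbitrarily rotated copies of a regular polygonal norm. Our second result shows that these weak solutions have the structure which the classical theory assumes (see Theorem \ref{teo:structure}).

\begin{theorem}\label{teo:intro2}
For a single norm, the interface in Theorem \ref{teo:intro1} is a locally finite network at every time. If the norm is crystalline, then at almost every time the network consists of locally finitely many segments, translating parallel to themselves, and of arcs at rest. The CH field is piecewise affine and minimal, so that $\kappa$ is the crystalline curvature in the sense of \cite{BCN,BKA}.
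\end{theorem}

Letting $\delta\to0$ removes the surgeries, but interfaces may then overlap. This gives the counterpart of \cite{KT,ST} for all norms in the plane (see Theorem \ref{teo:brakke}).

\begin{theorem}\label{teo:intro3}
For any single norm and every initial partition there is a global flow without surgeries, whose interface has integer multiplicity and admits a balanced CH field at almost every time. It satisfies a Brakke inequality, and the phases are $1/2$-H\"older continuous in time and move by \eqref{eq:law}.
\end{theorem}

In particular, the hexagonal flow of \cite{BKA} of any network bounding a partition can be continued for all times, whatever singularity it develops (Example \ref{exa:hex}).

As in \cite{Brakke,KT}, our approximation alternates a regularized motion with local modifications which reduce the energy. The proof has two main points. First, the modifications keep the partition almost minimal, in the sense of Almgren \cite{Almgren}, at a \emph{fixed} scale. This forces the convergence of the energies. A modification which gains energy $G$ changes an area $O(G^{4/3})$, so the infinitesimal ones leave no trace in the limit. Second, although neither $\nu$ nor $N$ need converge strongly, the balance of forces allows only one of them to oscillate at any given point (Proposition \ref{prop:averaging}). We also borrow paired calibrations from Lawlor and Morgan \cite{LM}, the use of tangency to exclude oscillations from \cite{Allard,DDG}, and the identification of the velocity through Brakke's inequality from \cite{MR,ST}.

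We prove no uniqueness statement. We do not know whether the surgeries can be avoided, or made finite in number, while keeping multiplicity one. Their areas can, however, be made to decay as fast as desired (Remark \ref{rem:small}).

\section{Preliminaries}

\subsection{Notation}
$D_r(x)$ is the open disc of center $x$ and radius $r$, and $D_r:=D_r(0)$. We write $a^\perp$ for the counterclockwise rotation of $a$ by $90^\circ$, and $a\times b:=a^\perp\cdot b$. A unit normal $\nu$ and the corresponding tangent $\tau$ are always related by $\nu=\tau^\perp$, and $\p_\tau Y:=(\nabla Y)\tau$. Rectifiable sets are Borel, countably $\cH^1$-rectifiable and of locally finite $\cH^1$-measure. Measures converge locally weakly$^*$. For $BV$ functions and sets of finite perimeter we refer to \cite{AFP}.

\subsection{Anisotropies}
Let $\phi$ be a norm on $\R^2$, $B^\phi$ its closed unit ball (the Wulff shape) and $\po$ its dual norm. Then $|N\cdot\xi|\le\po(\xi)$ for $N\in B^\phi$, and
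$$
\p\po(\nu)=\{N\in B^\phi:\ N\cdot\nu=\po(\nu)\}.
$$
This set is either a point or a facet of $B^\phi$. In the second case $\nu$ is called a \emph{facet normal}.

We fix $n\ge2$ and a family $\Phi$ of norms $\phi_{ij}=\phi_{ji}$, $1\le i\ne j\le n$, such that
\begin{equation}\label{eq:H}
\po_{ij}(\nu)<2\po_{ik}(\nu)\qquad\text{for $|\nu|=1$ and distinct $i,j,k$.}
\end{equation}
Positive constants $c,C$ depend only on $n$ and $\Phi$.

\subsection{Partitions and networks}
A \emph{partition} $E=(E_1,\dots,E_n)$ consists of sets of locally finite perimeter which, up to null sets, are disjoint and cover $\R^2$. For $i<j$ we orient $\Sigma_{ij}:=\p^*E_i\cap\p^*E_j$ by the outer normal $\nu$ of $E_i$, and on it we write $\po$ for $\po_{ij}$. We set
$$
\Sigma(E):=\bigcup_{i<j}\Sigma_{ij},\qquad \mu_E:=\po(\nu)\,\cH^1\res\Sigma(E).
$$
Let $\sigma_l(i,j)$ be $1$ if $l=i$, $-1$ if $l=j$, and $0$ otherwise. Then $D\chi_{E_l}=-\sigma_l\,\nu\,\cH^1\res\Sigma(E)$.

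The initial partition $E^0$ is assumed to satisfy $\int\Omega\,d\mu_{E^0}<+\infty$. Here $\Omega\equiv1$ if $E^0$ has finite energy, and $\Omega(x):=\exp(-\sqrt{1+|x|^2})$ otherwise. Thus $|\nabla\Omega|\le\Omega$ and $|\nabla^2\Omega|\le C\Omega$. Constants $C_T$ may depend also on $T$ and $\int\Omega\,d\mu_{E^0}$.

A \emph{network} is a closed set which, near each of its points, consists of finitely many (at least two) rectifiable simple arcs issuing from that point and otherwise disjoint. Points with three or more arcs are \emph{junctions}, and the components of the rest are \emph{edges}. We say that $\Sigma(E)$ is a network if $\spt\mu_E$ is a network and agrees with $\Sigma(E)$ up to an $\cH^1$-null set. In that case we identify the two sets. The phases on the two sides of an edge are constant along it.

\subsection{Cahn-Hoffman fields}

\begin{definition}[\textbf{CH field}]\label{def:CH}
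Let $\Sigma$ be rectifiable, with one of the norms of $\Phi$ measurably assigned to each point, and let $\theta:\Sigma\to\{1,2,\dots\}$ be locally integrable. A measurable field $N\in\p\po(\nu)$ is a \emph{CH field} on $(\Sigma,\theta)$, with \emph{curvature} $\kappa\in L^2_{\rm loc}(\theta\cH^1\res\Sigma)$, if
\begin{equation}\label{eq:CH}
\int_\Sigma\big(N\cdot\p_\tau Y+\kappa\,\tau\cdot Y\big)\,\theta\,d\cH^1=0\qquad\text{for all }Y\in C^1_c(\R^2;\R^2).
\end{equation}
If $\theta$ is not mentioned, then $\theta\equiv1$.
\end{definition}

Reversing the orientation changes the signs of $\nu,\tau,N$ and $\kappa$, and leaves \eqref{eq:CH} unchanged. On a network we recover the usual notion.

\begin{lemma}[\textbf{CH fields on networks}]\label{lem:network}
Let $\Sigma$ be a network, with one norm on each edge.
\begin{itemize}
\item[(a)] Condition \eqref{eq:CH} holds if and only if $N$ is locally absolutely continuous along each edge, up to its endpoints, with $\p_sN=\kappa\tau$, and $\sum_eN_e(p)=0$ at every junction $p$. Here $s$ is the arclength, and the arcs $e$ at $p$ are oriented away from $p$.
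\item[(b)] In this case $\int_\Gamma|\kappa|\,d\cH^1\ge c$ for every compact component $\Gamma$ of $\Sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Assume \eqref{eq:CH}. A point of an edge lies in a Jordan domain $U$ of which $\Sigma\cap U$ is a crosscut. Let $N'$ be a primitive of $\kappa\tau$ along this arc. For $a=1,2$ the measure $(N-N')_a\,\tau\,\cH^1\res\Sigma$ is divergence free in $U$, so it is the rotated gradient of some $u\in BV_{\rm loc}(U)$. This function is constant on the two components of $U\setminus\Sigma$, and its jump is $\pm(N-N')_a$. Hence $N-N'$ is constant. The balance condition and the converse follow by integrating by parts on the edges.

(b) Take $Y=(x-x_0)^\perp$ near $\Gamma$, with $x_0\in\Gamma$, and $Y=0$ on the rest of $\Sigma$. We get $\int_\Gamma\po(\nu)\,d\cH^1\le\operatorname{diam}(\Gamma)\int_\Gamma|\kappa|\,d\cH^1$, while $\operatorname{diam}(\Gamma)\le\cH^1(\Gamma)$.
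\end{proof}

\subsection{Lifted measures}
To record oscillations we use the compact set $\cP$ of all $(a,b,\nu,N)$, where $1\le a<b\le n$, $|\nu|=1$, and $N$ lies in a fixed closed disc containing all Wulff shapes in its interior. On $\cP$ we write $\tau=-\nu^\perp$, $\po=\po_{ab}(\nu)$ and $\sigma_l=\sigma_l(a,b)$. If $\lambda$ is a Radon measure on $\R^2\times\cP$, then $[F]_\lambda$ denotes the projection of $F\lambda$ to $\R^2$, and $\mu_\lambda:=[\po]_\lambda$.

The \emph{lift} of a partition with a field $N$ is the image of $\cH^1\res\Sigma(E)$ under the map $x\mapsto(x,i,j,\nu(x),N(x))$, $x\in\Sigma_{ij}$. It satisfies
\begin{equation}\label{eq:lift1}
D\chi_{E_l}=-[\sigma_l\nu]_\lambda,\qquad l=1,\dots,n.
\end{equation}
The lifted form of Definition \ref{def:CH}, for a function $K\in L^2_{\rm loc}(\lambda)$, is
\begin{equation}\label{eq:lift2}
N\in\p\po_{ab}(\nu)\ \ \lambda\text{-a.e.},\qquad
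\int\big(N\cdot\p_\tau Y+K\,\tau\cdot Y\big)\,d\lambda=0\quad\text{for all }Y\in C^1_c(\R^2;\R^2).
\end{equation}
We shall use the following standard fact \cite{Hutchinson}. If $\lambda^k\to\lambda$ and $K^k$ is locally bounded in $L^2(\lambda^k)$, then along a subsequence $K^k\lambda^k\to K\lambda$, and $\int fK^2d\lambda\le\liminf_k\int f(K^k)^2d\lambda^k$ for continuous $f\ge0$. Conditions \eqref{eq:lift1} and \eqref{eq:lift2} are stable under this convergence.

\section{$\Phi$-curvature flow of partitions}

Given a normal velocity $V$ on the interface, let $V_l:=V\,\nu\cdot\nu_{E_l}$ be the corresponding outer velocity of $\p^*E_l$. We extend every flow by $E(t):=E^0$ and $\kappa:=0$ for $t<0$, so that the identities below include the initial condition. All fields are jointly measurable in $(t,x)$.

\begin{definition}[\textbf{Flow with surgeries}]\label{def:flow}
A family of partitions $\{E(t)\}_{t\ge0}$ is a \emph{$\Phi$-curvature flow with $\delta$-surgeries} starting from $E^0$ if there are at most countably many triples $(t_m,x_m,G_m)\in[0,\infty)\times\R^2\times(0,\infty)$ such that, with $\mu_t:=\mu_{E(t)}$:
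\begin{itemize}
\item[(a)] for a.e. $t>0$, $\Sigma(E(t))$ has a CH field $N$ with curvature $\kappa$, and for all $T>0$
\begin{equation}\label{eq:bound}
\sup_{t\le T}\int\Omega\,d\mu_t+\int_0^T\!\!\int\Omega\kappa^2\,d\mu_t\,dt+\sum_{t_m\le T}\Omega(x_m)G_m\le C_T;
\end{equation}
\item[(b)] with $V:=-\po(\nu)\kappa$, in the sense of distributions in $\R\times\R^2$,
\begin{equation}\label{eq:transport}
\p_t\chi_{E_l}=V_l\,\cH^1\res\p^*E_l(t)\,dt+\sum_m\delta_{t_m}\otimes g_{lm}\,dx,
\end{equation}
where $g_{lm}$ vanishes outside $D_\delta(x_m)$ and $\|g_{lm}\|_{L^1}\le C\min\{\delta^2,G_m^{4/3}\}$;
\item[(c)] if $E^0$ has finite energy, then in the sense of distributions in $\R$
\begin{equation}\label{eq:energy}
\frac{d}{dt}\mu_t(\R^2)\le-\int\kappa^2\,d\mu_t-\sum_mG_m\delta_{t_m}.
\end{equation}
\end{itemize}
\end{definition}

Since $\min\{\delta^2,G^{4/3}\}\le\sqrt\delta\,G$, in case (c) we have $\sum_m\|g_{lm}\|_{L^1}\le C\sqrt\delta\,\mu_{E^0}(\R^2)$. Our main results are the following.

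\begin{theorem}[\textbf{Global existence}]\label{teo:existence}
For every $\delta\in(0,1/64]$ there is a $\Phi$-curvature flow with $\delta$-surgeries starting from $E^0$, with constants independent of $\delta$. Moreover, for every $t\ge0$,
\begin{equation}\label{eq:almin}
(1-\sqrt r)\,\mu_{E(t)}(D_r(x))\le\mu_F(D_r(x))
\end{equation}
whenever $r\le\delta$ and the partition $F$ agrees with $E(t)$ outside a compact subset of $D_r(x)$.
\end{theorem}

\begin{theorem}[\textbf{Structure of the flow}]\label{teo:structure}
Consider the flow given by Theorem \ref{teo:existence}.
\begin{itemize}
\item[(a)] If all $\phi_{ij}$ coincide, then $\Sigma(E(t))$ is a network for every $t\ge0$. If also $\ell:=\mu_{E^0}(\R^2)<+\infty$, it is empty for a.e. $t>C\ell^2$.
\item[(b)] Let all $\phi_{ij}$ be crystalline. For a.e. $t$ at which $\Sigma(E(t))$ is a network, $V$ is a nonzero constant on each of a locally finite family of segments parallel to facets, and vanishes elsewhere. The field $N$ is affine on these \emph{moving segments} and constant on the remaining arcs.
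\item[(c)] At the same times $N$ is minimal: if $\tilde N$ is a CH field with curvature $\tilde\kappa$, agreeing with $N$ outside a compact set, then
\begin{equation}\label{eq:minimal}
\int(\tilde\kappa^2-\kappa^2)\,d\mu_t=\int(\tilde\kappa-\kappa)^2\,d\mu_t .
\end{equation}
If there are finitely many moving segments, this holds for every CH field $\tilde N$.
\end{itemize}
\end{theorem}

\begin{theorem}[\textbf{Flow without surgeries}]\label{teo:brakke}
Let all $\phi_{ij}$ be equal to one norm $\phi$. There are partitions $E(t)$, with $E(0)=E^0$, and Radon measures $\mu_t$, with the following properties.
\begin{itemize}
\item[(a)] For a.e. $t>0$ we have $\mu_t=\theta\po(\nu)\cH^1\res\Sigma_t\ge\mu_{E(t)}$, with $\Sigma_t$ rectifiable and $\theta$ a positive integer, and $(\Sigma_t,\theta)$ has a CH field $N$ with curvature $\kappa$. The bound \eqref{eq:bound} holds without the sum.
\item[(b)] With $V:=-\po(\nu)\kappa$, \eqref{eq:transport} holds without the sum. In particular,
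$$\int\Omega\,|\chi_{E_l(t)}-\chi_{E_l(s)}|\,dx\le C_T\sqrt{t-s},\qquad 0\le s\le t\le T.$$
\item[(c)] There is a field $b\in L^2_{\rm loc}(\mu_t\,dt)$, with $b\cdot\nu=V$, and $b=-\kappa N$ wherever $\nu$ is not a facet normal, such that for all $0\le f\in C^\infty_c(\R\times\R^2)$
\begin{equation}\label{eq:brakke}
\int f(0,\cdot)\,d\mu_{E^0}+\int_0^\infty\!\!\int\big(\p_tf-f\kappa^2+b\cdot\nabla f\big)\,d\mu_t\,dt\ge0 .
\end{equation}
\end{itemize}
\end{theorem}

The proofs occupy Sections \ref{sec:existence}--\ref{sec:brakke}. They rest on the next four results, in which time plays no role. To distinguish them from the variables of $\cP$, we denote by $\bar\nu,\bar\tau$ the normal and the tangent of a given rectifiable set.

\begin{lemma}[\textbf{Calibration}]\label{lem:calibration}
If $E$ and $\lambda$ satisfy \eqref{eq:lift1}, then $\mu_\lambda\ge\mu_E$. If equality holds, then $\lambda=\cH^1\res\Sigma(E)\otimes\lambda_x$, and for $\cH^1$-a.e. $x\in\Sigma_{ij}$ and every $N_0\in\p\po_{ij}(\bar\nu)$ we have $(a,b)=(i,j)$ and $N_0\cdot\nu>0$ $\lambda_x$-a.e.
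\end{lemma}

\begin{proof}
Let $\lambda_x$ be the disintegration of the part of $\lambda$ whose projection is absolutely continuous with respect to $\cH^1\res\Sigma(E)$. For a.e. $x\in\Sigma_{ij}$, \eqref{eq:lift1} gives
$$
\po_{ij}(\bar\nu)=N_0\cdot\bar\nu=\int\tfrac12(\sigma_i-\sigma_j)\,N_0\cdot\nu\,d\lambda_x .
$$
If $(a,b)=(i,j)$, the integrand is $N_0\cdot\nu\le\po_{ab}(\nu)$. If the two pairs share one index, it is at most $\frac12\po_{ij}(\nu)<\po_{ab}(\nu)$ by \eqref{eq:H}. Otherwise it is zero. Both assertions follow.
\end{proof}

The following properties of divergence-measure fields are well known.

\begin{lemma}[\textbf{Tangency}]\label{lem:tangency}
Let $M$ be an $\R^d$-valued Radon measure on an open subset of $\R^d$, whose divergence is a Radon measure. Then $M$ vanishes on $\cH^1$-null sets, and its restriction to any $C^1$ hypersurface is tangent to that hypersurface.
\end{lemma}

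\begin{proof}
Let $u\in C^1$ and let $P\subset\R$ be compact and Lebesgue-null. Choose $q_k\in C^1(\R)$ with $q_k\to0$ uniformly, $0\le q_k'\le1$ and $q_k'\to\chi_P$ pointwise. Testing the divergence with $\zeta\,q_k(u)$, $\zeta\in C^1_c$, shows that $\nabla u\cdot M$ vanishes on $\{u\in P\}$. For the first assertion take $u=x_a$, and as $P$ the corresponding projection of a compact $\cH^1$-null set. For the second take $P=\{0\}$ and a local defining function $u$.
\end{proof}

The next lemma replaces Brakke's perpendicularity theorem.

\begin{lemma}[\textbf{Perpendicularity}]\label{lem:perp}
Let $\Sigma,\theta$ be as in Definition \ref{def:CH}, let $N\in\p\po(\bar\nu)$, and let $F\in L^1_{\rm loc}(\cH^1\res\Sigma;\R^2)$ satisfy
$$
\int_\Sigma\big(\theta N\cdot\p_{\bar\tau}Y+F\cdot Y\big)\,d\cH^1=0\qquad\text{for all }Y\in C^1_c(\R^2;\R^2).
$$
Then $F\cdot\bar\nu=0$ $\cH^1$-a.e. on $\Sigma$.
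\end{lemma}

\begin{proof}
Almost every point of $\Sigma$ lies on a $C^1$ curve $\Gamma$ such that $\Sigma\setminus\Gamma$ has $\cH^1$-density zero there. Take this point as the origin, with $\Gamma$ tangent to the $x_1$-axis, and let $r$ be small. For all $y$ with $r<|y|<2r$, outside a set of measure $o(r)$, the segment $(-r,r)\times\{y\}$ misses $\Sigma$. Choose compact sets of such heights, of positive measure, in $(r,2r)$ and in $(-2r,-r)$. There is a Lipschitz function $\eta$, equal to $1$ on $(-r,r)$ and to $0$ outside $(-2r,2r)$, whose derivative is constant on each of these two sets and zero elsewhere. It is a limit of $C^1$ functions whose derivatives converge boundedly and everywhere to $\eta'$. So we may test with $Y=\zeta(x_1)\eta(x_2)e$, where $\zeta\in C^1_c(-r,r)$ and $e\in\R^2$, and the term containing $\eta'$ vanishes. By the area formula, the function
$$
g(s):=\sum_{x\in\Sigma,\ x_1=s}\eta(x_2)\,\theta N\sign\bar\tau_1
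$$
belongs to $BV(-r,r)$, and $Dg$ is the projection of $\eta F\,\cH^1\res\Sigma$. Hence $g'(s)=\sum_{x_1=s}\eta F/|\bar\tau_1|$ for a.e. $s$.

Let $I$ be the set of those $s$ for which $\{s\}\times(-2r,2r)$ meets $\Sigma$ in exactly one point $x(s)$, lying on $\Gamma$. The points $x(s)$ cover $\Sigma\cap D_r$ up to a set of length $o(r)$. Orient them so that $\bar\tau_1>0$; then $g(s)=\theta N$ at $x(s)$. Split $I$ into countably many pieces on which $\theta$ and the norm are constant. On one piece $g$ takes values in $\theta B^\phi$. Thus, for $s,s'$ in that piece,
$$
g(s')\cdot\bar\nu(x(s))\le\theta\po(\bar\nu(x(s)))=g(s)\cdot\bar\nu(x(s)).
$$
At a density point of the piece where $g$ is differentiable, this gives $g'(s)\cdot\bar\nu(x(s))=0$. Hence $F\cdot\bar\nu=0$ at $x(s)$ for a.e. $s\in I$. The rectifiable set $\{F\cdot\bar\nu\ne0\}$ therefore has density zero at almost every point of $\Sigma$, so it is null.
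\end{proof}

\begin{proposition}[\textbf{Averaging}]\label{prop:averaging}
Let $(\lambda,K)$ satisfy \eqref{eq:lift2}, and let $\mu_\lambda$ be concentrated on a rectifiable set $\Sigma$. Then $\lambda=\cH^1\res\Sigma\otimes\lambda_x$. Suppose that, for a.e. $x$, $\lambda_x$-almost all labels $(a,b)$ carry the same norm $\phi$, and write $\mu_\lambda=\theta\po(\bar\nu)\cH^1\res\Sigma$.
\begin{itemize}
\item[(a)] For a.e. $x$ and every $N_0\in\p\po(\bar\nu)$, there is $\lambda_x$-a.e. a sign $\varsigma=\pm1$ such that
\begin{equation}\label{eq:dichotomy}
\varsigma N\cdot\bar\nu=\po(\bar\nu),\qquad \varsigma N_0\cdot\nu=\po(\nu).
\end{equation}
\item[(b)] Suppose that $\theta$ takes positive integer values. Let $\langle\cdot\rangle$ denote the mean with respect to $\po(\nu)\lambda_x$, and set
$$
\bar N:=\langle\varsigma N\rangle,\qquad\kappa:=\langle\varsigma K\rangle,\qquad b:=-\langle KN\rangle .
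$$
Then $\bar N$ is a CH field on $(\Sigma,\theta)$ with curvature $\kappa$. Moreover $\kappa^2\le\langle K^2\rangle$, $b\cdot\bar\nu=-\po(\bar\nu)\kappa$, and $b=-\kappa\bar N$ if $\bar\nu$ is not a facet normal.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{eq:lift2}, Lemma \ref{lem:tangency} applies to $[N_1\tau]_\lambda$ and $[N_2\tau]_\lambda$. The measure $\mu_\lambda=[N\cdot\tau^\perp]_\lambda$ is a linear combination of their components, so it vanishes on $\cH^1$-null sets. This gives the disintegration. Covering $\Sigma$ by $C^1$ curves, we also get
\begin{equation}\label{eq:tangent}
\int N\,(\tau\cdot\bar\nu)\,d\lambda_x=0\qquad\text{for a.e. }x.
\end{equation}

(a) We have $\tau\cdot\bar\nu=-\nu\times\bar\nu$, and by the Binet--Cauchy identity
$$
(N\times N_0)(\nu\times\bar\nu)=\po(\nu)\po(\bar\nu)-(N\cdot\bar\nu)(N_0\cdot\nu).
$$
The right-hand side is nonnegative, since $|N\cdot\bar\nu|\le\po(\bar\nu)$ and $|N_0\cdot\nu|\le\po(\nu)$. Its integral vanishes by \eqref{eq:tangent}. This proves \eqref{eq:dichotomy}.

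(b) Replace $(\nu,\tau,N,K)$ by $\varsigma(\nu,\tau,N,K)$, which changes neither \eqref{eq:lift2} nor $b$. Then $N\in\p\po(\bar\nu)$, so $\bar N\in\p\po(\bar\nu)$. We claim that
\begin{equation}\label{eq:stress}
\int N\otimes\tau\,d\lambda_x=\theta\bar N\otimes\bar\tau .
\end{equation}
If $\p\po(\bar\nu)$ is a facet, applying \eqref{eq:dichotomy} to its two endpoints gives $\nu=\bar\nu$ $\lambda_x$-a.e., and \eqref{eq:stress} is clear. Otherwise $N=N_0$ $\lambda_x$-a.e. Then $\int\nu\,d\lambda_x$ is parallel to $\bar\nu$ by \eqref{eq:tangent}, and its product with $N_0$ is $\int\po(\nu)\,d\lambda_x=\theta\po(\bar\nu)$. So it equals $\theta\bar\nu$, and \eqref{eq:stress} follows again.

Thus Lemma \ref{lem:perp} applies to $\bar N$ and $F:=\int K\tau\,d\lambda_x$, and $F$ is parallel to $\bar\tau$. By \eqref{eq:dichotomy},
$$
N_0\cdot F^\perp=\int K\po(\nu)\,d\lambda_x=\theta\po(\bar\nu)\kappa .
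$$
Hence $F=\theta\kappa\bar\tau$, which is \eqref{eq:CH}. The remaining assertions follow from Jensen's inequality and \eqref{eq:dichotomy}.
\end{proof}

\section{Proof of Theorem \ref{teo:existence}}\label{sec:existence}

For $k\ge1$ choose norms $\psi^k_{ij}$, of class $C^2$ away from the origin, converging to $\po_{ij}$ uniformly on the unit circle. Let $\mu^k_E$ be the energy measure built with these norms. We write $\psi$ for $\psi^k_{ij}(\nu)$ on $\Sigma_{ij}$, and set $N:=\nabla\psi^k_{ij}(\nu)$ and $\eps:=1/k$.

\smallskip
{\it Step 1: a regularized motion.} On $H^3(\R^2;\R^2)$, which embeds in the bounded $C^1$ fields, use the scalar product
$$
(v,w)_\eps:=\eps\int\big(v\cdot w+\eps^6\,\nabla^3v\cdot\nabla^3w\big)\,dx,
$$
with norm $\|\cdot\|_\eps$. Leibniz's rule and the interpolation inequality $\eps^j\|\nabla^jv\|_{L^2}\le C(\|v\|_{L^2}+\eps^3\|\nabla^3v\|_{L^2})$, $j\le2$, give
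\begin{equation}\label{eq:commutator}
(v,gv)_\eps\ge-C_g\,\eps\|v\|_\eps^2\qquad\text{for }0\le g\in C^\infty_c(\R^2).
\end{equation}

Let $E$ be a partition with $M:=\int\Omega\,d\mu^k_E<+\infty$. By the Lax--Milgram lemma there is a unique $v\in H^3$ such that, for all $w\in H^3$,
\begin{equation}\label{eq:v}
(v,w)_\eps+\int_{\Sigma(E)}\Big(\frac{\Omega\,(v\cdot\nu)(w\cdot\nu)}{\psi}+N\cdot\p_\tau(\Omega w)^\perp\Big)\,d\cH^1=0 .
\end{equation}
It satisfies $\|v\|_{C^1}\le C_kM$. Put $K:=-v\cdot\nu/\psi$. The choice $w=-Y^\perp/\Omega$ gives
\begin{equation}\label{eq:approxlaw}
\Big|\int_{\Sigma(E)}\big(N\cdot\p_\tau Y+K\,\tau\cdot Y\big)\,d\cH^1\Big|\le C_Y\sqrt\eps\,\|v\|_\eps,\qquad Y\in C^\infty_c(\R^2;\R^2).
\end{equation}

For small $h>0$ let $E'$ be the image of $E$ under the diffeomorphism $x\mapsto x+hv(x)$. Let $f=g\Omega$, where $g\equiv1$ or $0\le g\in C_c^\infty(\R^2)$. By the area formula,
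$$
\int f\,d\mu^k_{E'}=\int f\,d\mu^k_E+h\int_{\Sigma(E)}\big(\psi\,\nabla f\cdot v+fN\cdot\p_\tau v^\perp\big)\,d\cH^1+O(h^2).
$$
Here and below $O(h^2)$ is bounded by $h^2$, times a constant depending on the test function, times a constant depending on $k$ and on a bound for $M$. Since $N\cdot\nu=\psi$, expanding in the frame $(\tau,\nu)$ gives
$$
\psi\,\nabla f\cdot v-(\p_\tau f)\,N\cdot v^\perp=(v\cdot\nu)\,N\cdot\nabla f .
$$
Using also \eqref{eq:v} with $w=gv$, we obtain
\begin{equation}\label{eq:motion}
\int f\,d\mu^k_{E'}=\int f\,d\mu^k_E-h\int\big(fK^2+KN\cdot\nabla f\big)\,d\mu^k_E-h\,(v,gv)_\eps+O(h^2).
\end{equation}
A change of variables and the divergence theorem give, for $\zeta\in C^\infty_c(\R^2)$,
\begin{equation}\label{eq:volume}
\int_{E'_l}\zeta\,dx=\int_{E_l}\zeta\,dx-h\int\zeta\sigma_lK\,d\mu^k_E+O(h^2).
\end{equation}

\smallskip
{\it Step 2: surgeries.} Let $D=D_r(x)$ with $r\le\delta$ and $|x|\le k$. A \emph{surgery} in $D$ replaces $E$ by a partition $F$, equal to $E$ outside a compact subset of $D$, whose \emph{gain} satisfies
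\begin{equation}\label{eq:surgery}
G:=\mu^k_E(D)-\mu^k_F(D)\ge\max\{\sqrt r\,\mu^k_E(D),\,1/k\}.
\end{equation}
Put $p:=\mu^k_E(D)$. The functions $\chi_{F_l}-\chi_{E_l}$ have compact support in $D$ and total variation at most $Cp$. By the Sobolev inequality, their $L^1$ norms are at most $C\min\{r,p\}^2$. Since $G\ge\min\{r,p\}^{3/2}$,
\begin{equation}\label{eq:area}
\|\chi_{F_l}-\chi_{E_l}\|_{L^1}\le C\min\{\delta^2,G^{4/3}\}.
\end{equation}
For a Lipschitz function $f$,
\begin{equation}\label{eq:surgeryf}
\Big|\int f\,d(\mu^k_F-\mu^k_E)+f(x)G\Big|\le2rp\Lip(f|_D)\le2\sqrt\delta\,\Lip(f|_D)\,G .
\end{equation}
We have $\Omega\le2\Omega(x)$ in $D$, and $\delta\le1/64$. So a surgery lowers $M$ by at least $\Omega(x)G/2$, which is bounded below in terms of $k$. Therefore, after finitely many surgeries, chosen arbitrarily, no further surgery is possible. We call the result a \emph{stabilization} of $E$.

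\smallskip
{\it Step 3: the approximate flow.} Let $E^k(0)$ be a stabilization of $E^0$. For $t\in\{0,h,2h,\dots\}$, $t\le k$, let $E^k(t+h)$ be a stabilization of $E^k(t)'$. Extend $E^k$, and the corresponding fields $v^k,N^k,K^k$, as constants on each interval $[t,t+h)$. By \eqref{eq:motion} with $g\equiv1$, Young's inequality and Step 2,
$$
M(t+h)+\frac h2\int\Omega(K^k)^2\,d\mu^k_{E^k(t)}+h\|v^k\|_\eps^2+\frac12\sum\Omega(x)G\le(1+Ch)M(t)+O(h^2).
$$
The sum runs over the surgeries at time $t+h$. We choose $h=h_k\le1/k$ so small that, by induction, the scheme is defined up to time $k$, and the terms $O(h^2)$ add up to at most $1/k$ times a constant depending on the test function. Then for $T<k$
\begin{equation}\label{eq:apriori}
\sup_{t\le T}M(t)+\int_0^T\Big(\int\Omega(K^k)^2\,d\mu^k_{E^k(t)}+\|v^k\|_\eps^2\Big)dt+\sum_{\text{times}\,\le T}\Omega(x)G\le C_T .
\end{equation}

\smallskip
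{\it Step 4: passage to the limit.} We pass to subsequences without relabelling. By \eqref{eq:volume}, \eqref{eq:area} and \eqref{eq:apriori}, the functions $t\mapsto\int_{E^k_l(t)}\zeta\,dx$ have locally equibounded pointwise variation. Helly's theorem and the perimeter bound give partitions $E(t)$ such that $E^k(t)\to E(t)$ in $L^1_{\rm loc}$ for \emph{every} $t\ge0$.

For each $\rho>0$, a bounded region of space-time contains a bounded number of surgeries with gain at least $\rho$. By \eqref{eq:area}, those with smaller gain change a total area $O(\rho^{1/3})$ there. A diagonal argument therefore gives a countable list of limits $(t_m,x_m,G_m)$ with $G_m>0$. It also gives weak$^*$ limits $g_{lm}$ of the differences $\chi_{F_l}-\chi_{E_l}$, with the bounds required in Definition \ref{def:flow}(b). The remaining surgeries contribute nothing to the limit of $\p_t\chi_{E^k_l}$.

Let $\lambda^k_t$ be the lift of $(E^k(t),N^k)$. By \eqref{eq:apriori}, $\lambda^k_t\,dt\to\lambda_t\,dt$ and $K^k\lambda^k_t\,dt\to K\lambda_t\,dt$, with
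\begin{equation}\label{eq:R0}
\operatorname*{ess\,sup}_{t\le T}\int\Omega\,d\mu_{\lambda_t}+\int_0^T\!\!\int\Omega K^2\po\,d\lambda_t\,dt+\sum_{t_m\le T}\Omega(x_m)G_m\le C_T .
\end{equation}
The relations $N^k\cdot\nu=\psi^k_{ab}(\nu)$ and $N^k\cdot\xi\le\psi^k_{ab}(\xi)$ give $N\in\p\po_{ab}(\nu)$ in the limit. The right-hand side of \eqref{eq:approxlaw} tends to zero in $L^2(0,T)$. Hence
\begin{equation}\label{eq:R1}
E(t),\ \lambda_t\text{ and }K(t,\cdot)\text{ satisfy \eqref{eq:lift1} and \eqref{eq:lift2} for a.e. }t>0 .
\end{equation}
From \eqref{eq:volume} we get
\begin{equation}\label{eq:R2}
\p_t\chi_{E_l}=-[\sigma_lK\po]_{\lambda_t}\,dt+\sum_m\delta_{t_m}\otimes g_{lm}\,dx .
\end{equation}
Finally, let $0\le f\in C_c^\infty((-\infty,T)\times\R^2)$. Apply \eqref{eq:motion} and \eqref{eq:surgeryf} to $f(t,\cdot)$ and sum over the time steps. By \eqref{eq:commutator} and \eqref{eq:apriori}, the sum of the terms $-h(v,gv)_\eps$ is at most $O(\eps)$. We obtain
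\begin{multline}\label{eq:R3}
\int f(0,\cdot)\,d\mu_{E^0}+\int_0^\infty\!\!\int\big(\p_tf-fK^2-KN\cdot\nabla f\big)\po\,d\lambda_t\,dt\\
\ge\sum_mf(t_m,x_m)G_m-C_T\sqrt\delta\,\|\nabla f/\Omega\|_\infty .
\end{multline}

\smallskip
{\it Step 5: convergence of the energies.} Fix $t\ge0$, and write $E:=E(t)$ and $\mu^k:=\mu^k_{E^k(t)}$. Let $\mu$ be the limit of a subsequence of $\mu^k$. Applying Lemma \ref{lem:calibration} to a limit of the lifts $\lambda^k_t$, we get $\mu\ge\mu_E$.

Let $D=D_r(x)$, with $r\le\delta$ and $\mu(\p D)=0$, and let $F$ agree with $E$ outside a compact subset of $D$. For a.e. $\rho<r$ close to $r$ we have $\mu(\p D_\rho(x))=0$ and, along a further subsequence, the traces of $E^k(t)$ on $\p D_\rho(x)$ converge in $L^1$ to those of $E$. Let $F^k$ be equal to $F$ in $D_\rho(x)$ and to $E^k(t)$ elsewhere. No surgery on $E^k(t)$ is possible, so $F^k$ violates \eqref{eq:surgery}. Thus
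$$
\mu^k(D_\rho(x))\le\mu^k_F(D_\rho(x))+\sqrt r\,\mu^k(D)+o(1).
$$
Letting $k\to\infty$ and then $\rho\nearrow r$, we find
\begin{equation}\label{eq:limitmin}
(1-\sqrt r)\,\mu(D)\le\mu_F(D).
\end{equation}
With $F=E$, the Vitali--Besicovitch covering theorem gives $\mu\le\mu_E$. So the whole sequence $\mu^k$ converges to $\mu_E$. Now \eqref{eq:limitmin} is \eqref{eq:almin}; the condition $\mu(\p D)=0$ is removed by approximating $D$ from inside.

\smallskip
{\it Step 6: conclusion.} By Step 5 and dominated convergence, $\mu_{\lambda_t}=\mu_{E(t)}$ for a.e. $t$. By \eqref{eq:R1} and the equality case of Lemma \ref{lem:calibration}, only the label $(i,j)$ occurs over $\Sigma_{ij}$. So Proposition \ref{prop:averaging} applies with $\theta\equiv1$, and $\varsigma=1$ by the same lemma. It provides a CH field with curvature $\kappa=\langle K\rangle$. Now \eqref{eq:R2} becomes \eqref{eq:transport}, and \eqref{eq:bound} follows from \eqref{eq:apriori}, \eqref{eq:R0} and $\kappa^2\le\langle K^2\rangle$. If $\Omega\equiv1$, take $f=\eta(t)\zeta(x/R)$ in \eqref{eq:R3}, with $\zeta=1$ near the origin, and let $R\to\infty$. This gives \eqref{eq:energy}.
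\qed

\begin{remark}\label{rem:small}
Let $\omega:(0,\infty)\to(0,\infty)$ be continuous and increasing. In Step 2 we may require, in addition, that a surgery of gain $G$ changes an area at most $\omega(G)$. If \eqref{eq:limitmin} failed for $F=E$, the partitions $F^k$ would have gains bounded below, and would differ from $E^k(t)$ on areas tending to zero. So they would still be surgeries, and the energies still converge. We obtain a flow as in Definition \ref{def:flow} with $\|g_{lm}\|_{L^1}\le\omega(G_m)$, although \eqref{eq:almin} may be lost. For finite initial energy $\ell$, the $m$-th largest gain is at most $\ell/m$. Hence the areas of the surgeries can be made smaller than any prescribed positive sequence.
\end{remark}

\section{Proof of Theorem \ref{teo:structure}}\label{sec:structure}

\subsection{The interface is a network}
Let all norms coincide, and let $E=E(t)$. Filling a slightly smaller disc with one phase, we deduce from \eqref{eq:almin} that $\mu_E(D_r(x))\le Cr$ for $r\le\delta$.

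\smallskip
{\it Step 1: there are no small loops.} Let $J$ be a rectifiable Jordan curve of diameter $d\le\delta/2$, contained in $\Sigma(E)$ up to an $\cH^1$-null set, and let $U$ be its interior. At a.e. point of $J$ two different phases meet, one from inside and one from outside. Some ordered pair $(a,b)$ of inner and outer phases occupies a part of $J$ of length at least $d/n^2$. Transfer $E_a\cap U$ to the phase $b$. This removes that part of $J$ and creates no new interface. Since all norms coincide, \eqref{eq:almin} in a disc of radius $2d$ centered on $J$ gives $cd\le Cd^{3/2}$. So there is $\rho>0$ such that every such curve has diameter larger than $\rho$.

\smallskip
{\it Step 2: local structure.} Fix a center, and a disc $D$ of radius less than $\rho/2$. For a.e. radius, the oriented boundary of each $E_l$, restricted to $D$, is an integral $1$-current whose boundary lies on $\p D$. Such a current is a sum of countably many oriented simple rectifiable curves, with additivity of the masses and of the boundary masses \cite[4.2.25]{Federer}. None of these curves is closed, by Step 1. Hence $\Sigma(E)\cap D$ is, up to a null set, a finite union of simple arcs with endpoints on $\p D$.

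This union contains no Jordan curve. Add the arcs one at a time. Each new arc meets each component of the previous union in a connected set, since otherwise a Jordan curve would appear. So the union is a finite forest, with no free ends in $D$. Thus $\Sigma(E)$ is a network.

\smallskip
{\it Step 3: extinction.} A nonempty network of finite length has a compact component. By Lemma \ref{lem:network}(b) and the Cauchy--Schwarz inequality, $\mu_t(\R^2)\int\kappa^2d\mu_t\ge c$ for a.e. $t$ with $\mu_t\ne0$. By \eqref{eq:energy}, $\mu_t(\R^2)^2$ decreases at a rate at least $c$ as long as it is positive. This proves (a).

\subsection{The velocity selects the minimal field}
Now let all norms be crystalline. A \emph{facet segment} is a nondegenerate straight piece of an edge whose normal is a facet normal of the norm on that edge.

\smallskip
{\it Step 1: compatibility of the velocities.} We claim that for a.e. $t$ at which the interface is a network:
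\begin{itemize}
\item[(i)] $V$ is constant on each facet segment;
\item[(ii)] at each junction there is $w\in\R^2$ such that $V_e=w\cdot\nu_e$ for all arcs $e$ which begin with a facet segment.
\end{itemize}
By Step 4 of Section \ref{sec:existence}, the functions $t\mapsto\int_{E_l(t)}\zeta\,dx$ have locally bounded pointwise variation. By \eqref{eq:transport}, their derivative is $\int_{\p^*E_l(t)}\zeta V_l\,d\cH^1$ for a.e. $t$. We use this for countably many $\zeta$.

Let $\nu_0$ be one of the finitely many facet normals. Let $Q=I\times J$ be a rectangle with rational vertices in the coordinates $(s,y)=(x\cdot\tau_0,x\cdot\nu_0)$. Let $Z(Q,l)$ be the set of times at which
$$
E_l(t)\cap Q=\{y<H(t)\}\cap Q
$$
for some height $H(t)$ in the middle third of $J$. Take $\zeta=\zeta_1(s)\zeta_2(y)$, where $\zeta_2\in C^\infty_c(J)$ equals $1$ on the middle third, and $\zeta_1$ ranges over a countable dense subset of $C^\infty_c(I)$. On $Z(Q,l)$ we have
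$$
\int_{E_l(t)}\zeta\,dx=\big(H(t)+\text{const}\big)\int\zeta_1\,ds .
$$
A subset of $\R$ has only countably many isolated points. So for a.e. $t\in Z(Q,l)$ the height has a derivative $H'(t)$ along $Z(Q,l)$, and $V_l=H'(t)$ a.e. on the segment. Every interior point of a facet segment lies in such a rectangle, and (i) follows.

Next take finitely many such pairs $(Q_e,l_e)$, with normals $\nu_e$. Let $Z$ be the set of times in $\bigcap_eZ(Q_e,l_e)$ at which the lines $\{x\cdot\nu_e=H_e(t)\}$ have a common point. On $Z$ the vector $(H_e(t))_e$ lies in the linear space $\{(w\cdot\nu_e)_e:w\in\R^2\}$. Hence so does $(H_e'(t))_e$, for a.e. $t\in Z$. There are countably many sets $Z$, so (ii) follows.

\smallskip
{\it Step 2: the moving segments.} Fix such a time, at which also a CH field exists. Call \emph{moving} the maximal facet segments on which $V\ne0$. On a moving segment, $N$ is affine and nonconstant by (i) and Lemma \ref{lem:network}, so the segment is bounded. If $N$ is in the relative interior of a facet at some point of an edge, then by continuity the edge is a facet segment near that point. Consequently $N$ is a vertex of the Wulff shape at each endpoint of a moving segment which is not a junction.

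If neither endpoint is a junction, the two vertices are distinct, so $\int|\kappa|\,d\cH^1\ge c$ on the segment. The length, the number of junctions and $\int|\kappa|\,d\cH^1$ are locally finite. Hence the moving segments are locally finite in number. Any other point of an edge either lies in a facet segment on which $V=0$, or has $N$ at a vertex. In both cases $\p_sN=0$ a.e. This proves (b).

\smallskip
{\it Step 3: minimality.} Let $W:=\tilde N-N$. Suppose that $W(q)\ne0$ at a point $q$ of an edge, possibly an endpoint. Near $q$, the set $\p\po(\nu)$ contains the two distinct points $N$ and $\tilde N$, so it is a facet. By continuity it is the only facet containing both $N(q)$ and $\tilde N(q)$. So the edge is a facet segment near $q$, and $W(q)$ is parallel to $\tau$.

By maximality, $W$ therefore vanishes at each endpoint of a moving segment which is not a junction. Only finitely many moving segments meet the support of $W$. Integrating on each of them, and orienting the arcs away from the junctions, we get
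$$
\int\kappa(\tilde\kappa-\kappa)\,d\mu_t=-\int V\,\tau\cdot\p_sW\,d\cH^1=\sum_{p\text{ junction}}\ \sum_{e\text{ at }p}V_e\,\tau_e\cdot W_e(p).
$$
Here the inner sum may be taken over all arcs with $W_e(p)\ne0$, because those which do not begin with a moving segment have $V_e=0$. For these arcs $W_e(p)$ is parallel to $\tau_e$, so by (ii)
$$
V_e\,\tau_e\cdot W_e(p)=w\cdot W_e(p)^\perp .
$$
Both fields are balanced, that is, $\sum_eW_e(p)=0$. Hence $\int\kappa(\tilde\kappa-\kappa)\,d\mu_t=0$, which is \eqref{eq:minimal}.
\qed

\section{Proof of Theorem \ref{teo:brakke}}\label{sec:brakke}

In this section there is a single norm $\phi$. We need a version of Allard's integral compactness theorem which holds for all norms.

\begin{proposition}[\textbf{Integrality}]\label{prop:integrality}
Let $E^k$ be partitions whose interfaces $S_k$ are networks, with CH fields $N^k$ and curvatures $\kappa^k$. Suppose that $\mu_{E^k}\to\mu$ and that $\kappa^k$ is locally bounded in $L^2(\mu_{E^k})$. Then $\mu=\theta\po(\nu)\cH^1\res\Sigma$, with $\Sigma$ rectifiable and $\theta$ a positive integer.
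\end{proposition}

\begin{proof}
{\it Step 1.} Fix $R>0$. A component of $S_k\cap\overline{D_{R+1}}$ which meets $D_R$ either has length at least $1$, or is a compact component of $S_k$. By Lemma \ref{lem:network}(b), the number of these components is bounded. By the theorems of Blaschke and Go\l\k{a}b, a subsequence of them converges in the Hausdorff distance to finitely many continua of finite length, and such continua are rectifiable \cite[Chapter 3]{Falconer}. Their union contains $D_R\cap\spt\mu$. So $\spt\mu$ is rectifiable.

Along a subsequence, the lifts and the curvatures converge to a pair $(\lambda,K)$ satisfying \eqref{eq:lift2}, with $\mu_\lambda=\mu$. Proposition \ref{prop:averaging}(a) gives the required form of $\mu$, with a real density $\theta\ge0$, together with \eqref{eq:dichotomy}. It remains to prove that $\theta$ is an integer.

\smallskip
{\it Step 2.} At a.e. $x_0$ the blow-ups of $\lambda$ converge to $\cH^1\res L\otimes\lambda_{x_0}$, where $L$ is the tangent line, with normal $\nu_0$. Write $\theta=\theta(x_0)$. The integral of $|\kappa^k|$ is invariant under dilations, and by the Cauchy--Schwarz inequality
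$$
\limsup_k\int_{S_k\cap D_r(x_0)}|\kappa^k|\,d\cH^1\le C(x_0)\,\mu(\overline{D_r(x_0)})^{1/2}\longrightarrow0\qquad\text{as }r\to0 .
$$
After a diagonal choice of dilations we may thus assume that the lifts converge to $\cH^1\res L\otimes\lambda_{x_0}$, and that $\int|\kappa^k|\,d\cH^1\to0$ on bounded sets.

Fix $N_0\in\p\po(\nu_0)$, and use the coordinates $s:=-N_0^\perp\cdot x$ and $y:=\nu_0\cdot x$. Then $\p_\tau s=N_0\cdot\nu$. In particular $L\cap\{0<s<1\}$ has length $1/\po(\nu_0)$, and its limit energy is $\theta$. Take $\eta\in C^1_c(-2,2)$ with $\eta=1$ on $[-1,1]$, and define for $0<s<1$
$$
g_k(s):=\sum_{x\in S_k,\ s(x)=s}\eta(y)\,(N^k\cdot\nu_0)\sign(N_0\cdot\nu).
$$
Test \eqref{eq:CH} with $Y=\zeta(s)\eta(y)\nu_0$, $\zeta\in C^1_c(0,1)$. The terms containing $\eta'$ or $\kappa^k$ are $o(1)\|\zeta\|_\infty$. By the area formula, the total variation of $g_k$ tends to zero. By the area formula and \eqref{eq:dichotomy}, $\int_0^1g_k\,ds\to\theta\po(\nu_0)$. Hence $g_k\to\theta\po(\nu_0)$ in $L^1(0,1)$.

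Let $n_k(s)$ be the number of points of $S_k$ with coordinate $s$ and $|y|<1$. Then
$$
\int_0^1|g_k-\po(\nu_0)n_k|\,ds\le o(1)+\int_{S_k\cap\{0<s<1,\,|y|<1\}}\Big(\po(\nu_0)|N_0\cdot\nu|-(N^k\cdot\nu_0)(N_0\cdot\nu)\Big)\,d\cH^1 .
$$
The right-hand side tends to zero by \eqref{eq:dichotomy}. So the integer-valued functions $n_k$ converge to $\theta$ in $L^1(0,1)$, and $\theta$ is an integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:brakke}]
{\it Step 1: compactness.} Take a sequence $\delta\to0$, and let $(E^\delta,\lambda^\delta,K^\delta)$ be the objects constructed in Section \ref{sec:existence}. The constants in \eqref{eq:R0} and \eqref{eq:R3} do not depend on $\delta$. By \eqref{eq:R2}, the functions $\chi_{E^\delta_l}$ are bounded in $BV_{\rm loc}(\R\times\R^2)$. For $0\le\zeta\in C_c^\infty(\R^2)$, the functions $t\mapsto\int\zeta\,d\mu_{E^\delta(t)}$ are locally equibounded. By \eqref{eq:R3}, their derivatives are bounded above by measures of locally equibounded mass, so they too are bounded in $BV_{\rm loc}$. Along a subsequence,
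$$
E^\delta(t)\to E(t),\qquad\mu_{E^\delta(t)}\to\mu_t\qquad\text{for a.e. }t,
$$
and $(\lambda^\delta,K^\delta)$ converges to some $(\lambda,K)$, with $\mu_{\lambda_t}=\mu_t$. The surgeries locally change an area $O(\sqrt\delta)$. Hence \eqref{eq:R0}--\eqref{eq:R3} hold for the limit, without the sums and without the term in $\sqrt\delta$.

\smallskip
{\it Step 2: the CH field.} By Fatou's lemma, for a.e. $t$ there is a subsequence along which $\int\Omega(\kappa^\delta)^2d\mu_{E^\delta(t)}$ is bounded. By Theorem \ref{teo:structure}(a) and Proposition \ref{prop:integrality}, $\mu_t$ has integer multiplicity. We can therefore apply Proposition \ref{prop:averaging}(b) to $\lambda_t$, and obtain $N$, $\kappa$ and $b$. Lemma \ref{lem:calibration} gives $\mu_t\ge\mu_{E(t)}$, and \eqref{eq:R3} gives \eqref{eq:brakke}. This proves (a) and (c).

\smallskip
{\it Step 3: the velocity of the phases.} By \eqref{eq:R2}, $\p_t\chi_{E_l}$ is absolutely continuous with respect to $\mu_t\,dt$. It is also concentrated on the reduced boundary $\Gamma$ of the space-time set $\{(t,x):x\in E_l(t)\}$. By the coarea formula, the part of $\Gamma$ where the spatial component of the normal vanishes has $\cH^1$-null slices for a.e. $t$. So this part is null for $\mu_t\,dt$, and does not carry $\p_t\chi_{E_l}$. It follows that, for some function $U$,
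$$
(\p_t,D_x)\chi_{E_l}=(U,-\nu_{E_l})\,\cH^1\res\p^*E_l(t)\,dt .
$$
In particular $(U,-\nu_{E_l})$ is normal to $\Gamma$.

By \eqref{eq:brakke}, the divergence of the vector measure $(1,b)\,\mu_t\,dt$ in $(0,\infty)\times\R^2$ is a nonpositive distribution, hence a measure. Up to an $\cH^2$-null set, $\Gamma$ is covered by countably many $C^1$ surfaces. By Lemma \ref{lem:tangency} and $\mu_t\ge\mu_{E(t)}$, the vector $(1,b)$ is tangent to $\Gamma$ a.e. with respect to $\cH^1\res\p^*E_l(t)\,dt$. Thus $U=b\cdot\nu_{E_l}=V_l$, which is \eqref{eq:transport} without the sum.

Finally, the Cauchy--Schwarz inequality and the bound in (a) give the H\"older estimate, after changing $E(t)$ on a null set of times. Since \eqref{eq:transport} holds across $t=0$, we have $E(0)=E^0$.
\end{proof}

\section{Examples}

\begin{example}\label{exa:hex}
Let $B^\phi$ be a regular hexagon, and consider the flow of a simple network constructed in \cite{BKA}, with finite maximal time $T^\dag$. Suppose that each edge separates two different components of the complement; this excludes, for instance, the handle of a spoon. These components form a partition $E(t)$. Repeat the computation leading to \eqref{eq:motion}, with $v$ the piecewise affine velocity of the network, and with Lemma \ref{lem:network}(a) in place of \eqref{eq:v}. It gives
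$$
\frac d{dt}\int\Omega\,d\mu_{E(t)}=-\int\big(\Omega\kappa^2+\kappa N\cdot\nabla\Omega\big)\,d\mu_{E(t)} .
$$
So the weighted energy and the total dissipation are bounded on $[0,T^\dag)$. As $t\nearrow T^\dag$, the phases converge in $L^1_{\rm loc}$ to a partition of finite weighted energy. Theorems \ref{teo:existence} and \ref{teo:brakke} apply to this limit, with no condition on its angles, on its junctions or on the way it was reached. For the first continuation, Theorem \ref{teo:structure} shows that the interface remains a network, and that its velocity is still given by the minimum problem used in \cite{BKA}. The only new pieces are arcs at rest with a constant CH field, which need not be polygonal.
\end{example}

\begin{example}
Let $\phi$ be the norm whose Wulff shape is a regular polygon with $2m\ge4$ sides, and let each $\phi_{ij}$ be obtained from $\phi$ by an arbitrary rotation. On the unit circle $\max\po/\min\po=1/\cos\frac{\pi}{2m}\le\sqrt2$, so \eqref{eq:H} holds. Theorem \ref{teo:existence} then gives a global polycrystalline flow, for any number of grains and any choice of the orientations.
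\end{example}

\end{document}
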